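\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hL}{\widehat{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Fast computation of transient distributions of nonreversible Markov chains:
a square-root bound and its optimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The distribution of a reversible Markov chain at a given time can be computed to high
precision in nearly linear time. For a general chain with $n$ states and $m$
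transitions, the known methods for time $t$ cost $mt$, $mn$ or $n^\omega$ operations, up
to logarithms. This paper gives an algorithm that costs $\Ot(m\sqrt{\min\{n,t\}})$
arithmetic operations for every continuous-time chain and every lazy random walk on a
directed graph. For sparse chains this is $\Ot(n^{3/2})$, with only polylogarithmic
dependence on stiffness and accuracy. A separate continuous-time algorithm uses a field-of-values argument of
Southworth, Krzysik, Pazner and De Sterck, by which one shifted copy of a dissipative
matrix preconditions another. With real shifts it gives the factor $\sqrt t$. The factor
$\sqrt n$ comes from showing that, for a Markov generator, few complex shifts are hard to
precondition, and from a nearly linear solver for each of them. Under the $k$-cycle
hypothesis the exponent $1/2$ cannot be lowered, and for walks that are not lazy the bound
$\Ot(m\min\{n,t\})$ is already optimal. Under that hypothesis, this answers in the negative
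a question of Ahmadinejad, Peebles, Pyne, Sidford and Vadhan on high-precision estimation
of random walks in nearly linear time.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Transient distributions}

Consider a continuous-time Markov chain on $n$ states. Its distribution solves the forward
equation
\[
p'(t)=Qp(t),\qquad p(0)=p,
\]
where $Q$ has nonnegative off-diagonal entries and zero column sums. Choose the unit of
time so that the largest exit rate is one. Then $Q=P-I$ with $P$ column stochastic, and $t$
measures the stiffness of the problem. We assume $t\ge1$ and let $m\ge n$ be the number of
nonzeros in $P$. The distribution at time $t$, and its two discrete-time analogues for
integer $t$, all have the form $f(P-I)p$, with $f$ one of
\begin{equation}\label{eq:f}
f_{\rm exp}(z)=e^{tz},\qquad f_{\rm lazy}(z)=(1+z/2)^t,\qquad f_{\rm walk}(z)=(1+z)^t .
\end{equation}
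The problem is to compute this vector with $\ell^1$-error at most $\eps\in(0,1/2)$, at a
cost that is polylogarithmic in $1/\eps$.

The difficulty lies in oscillation. A reversible generator has real spectrum, where
$e^{tz}$ is close to a rational function of logarithmic degree. A general generator can
have eigenvalues anywhere in the disk $|z+1|\le1$. On the boundary of that disk, $e^{tz}$
turns about $\sqrt t$ times before it decays.

\begin{remark}[Cost model]\label{rem:model}
We count exact arithmetic operations, comparisons and evaluations of elementary functions,
and do not analyze rounding errors. Integer parts are taken only of numbers bounded by a
polynomial in $nt/\eps$. The notation $\Ot$ hides powers of $\log(nt/\eps)$. Algorithms
are randomized and succeed with high probability in $n$. We may assume
$\log(t/\eps)\le n$, since otherwise dense repeated squaring costs $\Ot(1)$.
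\end{remark}

\subsection{Outline}

This paper determines how the cost of \eqref{eq:f} grows with $n$ and $t$. There are two
main results.
\begin{itemize}
\item For $f_{\rm exp}$ and $f_{\rm lazy}$, and \emph{every} chain,
$\Ot(m\sqrt{\min\{n,t\}})$ operations suffice (Theorem~\ref{th:main}).
\item Unless the $k$-cycle hypothesis fails, the exponent $1/2$ cannot be lowered, even for
one entry of the answer. For $f_{\rm walk}$, the same holds for the exponent $1$ in the
known bound $\Ot(m\min\{n,t\})$ (Theorem~\ref{th:lower}).
\end{itemize}

Section~\ref{sec:background} reviews earlier work and changes variables so that the
generator is dissipative. Section~\ref{sec:real} obtains the factor $\sqrt t$ from real
shifts alone. Sections~\ref{sec:count} and~\ref{sec:solver} supply the two ingredients for
the factor $\sqrt n$: a bound on the integral of the resolvent norm, and a solver for
complex shifts. The algorithm is given in Section~\ref{sec:alg} and the lower bound in
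Section~\ref{sec:lower}. Longer proofs are in Appendix~\ref{app}.

\section{Background}\label{sec:background}

\subsection{Motivation and previous work}

The standard method for transient analysis is uniformization \cite{jensen}, which sums a
Poisson mixture of the vectors $P^kp$ in $\Ot(mt)$ operations. Its cost on stiff models is
a long-recognized obstacle \cite{reibman}. Repeated squaring \cite{moler} takes
$\Ot(n^\omega)$ operations, where $\omega\ge2$ is the exponent of matrix multiplication. In
exact arithmetic one can also reduce a high power modulo the minimal polynomial of a Krylov
sequence \cite{wiedemann}, in $\Ot(mn)$ operations. All three are at least quadratic when
$t\ge n$. Implicit integrators and shift-and-invert Krylov methods \cite{eshof} often do
better in practice, but we know of no better guarantee for them on general chains.

For undirected graphs, Orecchia, Sachdeva and Vishnoi \cite{osv} combined rational
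approximation with Laplacian solvers to reach $\Ot(m)$; see also \cite{sv}. For directed
graphs, Cohen et al.\ \cite{ckppsv,ckkpprs} obtained nearly linear algorithms for
stationary distributions, PageRank and hitting times, but not for distributions at a fixed
time. Ahmadinejad et al.\ \cite{akmpsv} estimate powers to high precision in small space,
through a linear system of size $mt$. Ahmadinejad, Peebles, Pyne, Sidford and Vadhan
\cite{appsv} sparsify powers of Eulerian walks in nearly linear time, at a cost that is
polynomial in the inverse accuracy. For high precision they list the bounds $mt$ and
$n^\omega\log t$, and they ask whether an entry of $P^t$ can be estimated in nearly linear
time.

Shifted preconditioning also appears in implicit Runge--Kutta methods. Southworth, Krzysik, Pazner and
De~Sterck \cite{skpd} precondition a conjugate pair of shifts $\lambda,\bar\lambda$ by the
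real shift $|\lambda|$, used twice. By expanding norms into terms that the field of values
makes nonnegative, they bound the condition number by $|\lambda|/\re\lambda$ for every
dissipative matrix. They also show that the bound is attained by matrices with imaginary
eigenvalues. We first use their preconditioner as it stands, in a separate real-shift algorithm. We then show that a Markov
generator comes near this extreme case in only a few directions, so that few complex shifts
suffice to precondition all the others.

The count of these directions (Lemma~\ref{lem:index}) uses cycle decompositions and
effective resistances, which give a related trace bound of order $n^2$ in \cite{ckppsv}.
Restrictions that the number of states places on oscillating eigenvalues are classical
\cite{kellogg}; see also the recent preprint \cite{clock}. What we need is a bound on
resolvent norms, which eigenvalues alone do not provide. Our solver uses the squaring
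recursion of Peng and Spielman \cite{ps} with the sparsifiers of \cite{appsv}, where the
recursion is analyzed for normal matrices and the non-normal case is left open. The idea of
measuring error in a norm assembled from all levels is from \cite{ckkpprs}. The lower bound
adapts a reduction of Potechin and Shallit \cite{potechin} for unary automata.

\subsection{A dissipative framework}

Throughout, $\|\cdot\|$ is the Euclidean norm or the operator norm it induces. An
\emph{Eulerian chain} is given by an irreducible nonnegative matrix $\Phi$ whose $i$th row
and $i$th column have the same sum $d_i$. Its transition matrix is $\Phi D^{-1}$, where
$D=\operatorname{diag}(d_i)$. Define
\begin{equation}\label{eq:WL}
W:=D^{-1/2}\Phi D^{-1/2},\qquad L:=W-I .
\end{equation}
The Cauchy--Schwarz inequality gives $\|W\|\le1$. Hence $L$ is dissipative, that is,
$\re x^*Lx\le0$ for all $x$. We use two published algorithms.

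\begin{fact}[PageRank \cite{ckppsv,ckkpprs}]\label{fact:pr}
For column stochastic $P$, a distribution $p$ and $\alpha,\delta\in(0,1)$, the vector
$\alpha(I-(1-\alpha)P)^{-1}p$ can be computed with error at most $\delta$ in
$m\log^{O(1)}(n/(\alpha\delta))$ operations.
\end{fact}

\begin{fact}[Singular value sparsifiers of powers \cite{appsv}]\label{fact:sv}
Let $\Phi$ be Eulerian with $m$ nonzero entries, all integers at most $u$. Given an integer
$\ell\ge1$ and $\delta\in(0,1)$, set $\Xi=(\log(nu\ell)/\delta)^{O(1)}$. In $m\Xi$
operations one can compute a matrix $\widetilde W$ with at most $n\Xi$ nonzeros such that,
for all $x,y\in\mathbb C^n$,
\[
|x^*(\widetilde W-W^\ell)y|^2\le\delta^2
\big(\|x\|^2-\|(W^\ell)^*x\|^2\big)\big(\|y\|^2-\|W^\ell y\|^2\big).
\]
\end{fact}

Over a fixed time horizon, every chain is close to an Eulerian one. The proof uses a
PageRank vector for the scaling, in the spirit of \cite{ckppsv}.

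\begin{lemma}[Eulerian model]\label{lem:euler}
In $\Ot(m)$ operations one can compute an Eulerian $\Phi$ on the original states and one
extra state, with $O(m)$ nonzero integer entries of size $(nt/\eps)^{O(1)}$, such that
\[
\|f(\Phi D^{-1}-I)p-f(P-I)p\|_1\le\eps/2
\]
for each $f$ in \eqref{eq:f} and each distribution $p$ on the original states.
\end{lemma}
\begin{proof}
Let $\mu=\eps/(12t)$ and $x=\mu((1+\mu)I-P)^{-1}\mathbf 1$. Then $x\ge(\mu/2)\mathbf 1$,
$\|x\|_1=n$, and $x/n$ is a PageRank vector. By Fact~\ref{fact:pr}, compute $\tilde x$ with
$\|\tilde x-x\|_\infty\le\mu/(8n)$. Put $\Lambda=\lceil8n/\mu^2\rceil$ and
$d_i=\lceil\Lambda\tilde x_i\rceil$. Then $d=\Lambda(x+e)$ with $\|e\|_\infty\le\mu/(4n)$.
It follows that $d_i\ge2n/\mu$ and
\[
(1+\mu)d-Pd=\Lambda\big(\mu\mathbf 1+(1+\mu)e-Pe\big)\ge0 .
\]
Set $\Phi_{ji}=\lfloor P_{ji}d_i/(1+2\mu)\rfloor$. The $i$th row sum and the $i$th column
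sum are both less than $d_i$. Add a state $\star$, and choose $\Phi_{i\star}$ and
$\Phi_{\star i}$ to raise both sums to $d_i$. The result is irreducible and Eulerian.

Transition probabilities between original states have not increased, and a step goes to
$\star$ with probability at most $2\mu+n/d_i\le3\mu$. So the two walks can be coupled to
separate with probability at most $3\mu$ per step. Each $f$ describes a walk with an
independent number of steps, of mean at most $t$. The $\ell^1$-distance is therefore at
most $6\mu t$.
\end{proof}

Now $f(\Phi D^{-1}-I)p=D^{1/2}f(L)v$, where $v=D^{-1/2}p$ has $\|v\|\le1$. It is therefore
enough to compute $f(L)v$ with Euclidean error
\begin{equation}\label{eq:eps0}
\eps_0:=\eps/(2\sqrt{\tr D})=(nt/\eps)^{-O(1)} .
\end{equation}
In Section~\ref{sec:prec} and the appendix, $n\ge2$ denotes the order of $L$.

\section{Preconditioning the resolvent}\label{sec:prec}

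\subsection{Real shifts and conjugate pairs}\label{sec:real}

We begin with an algorithm that needs no new solver. It takes about $\sqrt t$ steps of a
Gauss method of logarithmic order, and treats each conjugate pair of poles as in
\cite{skpd}. The following is their estimate, in the form needed for a stationary
iteration.

\begin{lemma}[Conjugate pairs, after \cite{skpd}]\label{lem:pair}
Let $\hL$ be dissipative and $\lambda=\eta+\ii\beta$ with $\eta>0$. Put $\gamma=|\lambda|$,
$\theta=\eta/\gamma$ and $Y=2\gamma\hL(\gamma I-\hL)^{-2}$. Then $\|Y\|\le1$ and
\begin{equation}\label{eq:pair}
\big[(\eta I+\hL)^2+\beta^2I\big]\big[(\eta I-\hL)^2+\beta^2I\big]^{-1}
=I+2\theta Y\sum_{k\ge0}\big(-(1-\theta)Y\big)^k .
\end{equation}
\end{lemma}
\begin{proof}
For every $w$,
\begin{align*}
\|(\gamma I-\hL)^2w\|^2={}&\|(\gamma^2I+\hL^2)w\|^2-4\gamma^3\re w^*\hL w\\
&-4\gamma\re(\hL w)^*\hL(\hL w)+4\gamma^2\|\hL w\|^2 .
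\end{align*}
All four terms are nonnegative, and keeping only the last gives $\|Y\|\le1$. The two
brackets in \eqref{eq:pair} differ by $4\eta\hL$, and the second equals
$(\gamma I-\hL)^2(I+(1-\theta)Y)$.
\end{proof}

\begin{theorem}[Real shifts]\label{th:real}
Let $\|W\|\le1$, $L=W-I$ and $\|v\|\le1$. Then $e^{tL}v$ can be computed with error at most
$\eps_0$ by $O(\sqrt t\,\log^{7/2}(2t/\eps_0))$ vector operations and solves with matrices
$\gamma I-hL$, where $\gamma>1$ and $0<h\le\sqrt t$.
\end{theorem}
\begin{proof}
Let $N=\lceil(12t\log(4/\eps_0))^{1/2}\rceil$ and $h=t/N$, and let $s\ge2$ be the least
integer with $N4^{-s}\le\eps_0/2$. The $s$-stage Gauss method is A-stable, and its
stability function is the Pad\'e approximant $r(x)=\Pi(x)/\Pi(-x)$ \cite{hw}. Here
\begin{align*}
\Pi(x)&=\sum_{j=0}^s\frac{(2s-j)!\,s!}{(2s)!\,j!\,(s-j)!}x^j,\\
\Pi(-x)e^x-\Pi(x)&=\frac{(-1)^sx^{2s+1}}{(2s)!}\int_0^1e^{xu}u^s(1-u)^s\,du .
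\end{align*}
The $j$th coefficient of $\Pi$ is at most $2^{-j}/j!$. For $|x|\le1$ this gives
$|\Pi(-x)|>1/3$, and so $|r(x)-e^x|\le4^{-s}$ if also $\re x\le0$.

Let $|x+h|\le h$, so that $|x|^2\le-2h\re x$. If $|x|\le1$, then
$|r(x)^N-e^{Nx}|\le N4^{-s}$. If $|x|>1$, put $\rho=|x+1|/|x-1|$. Then
$1-\rho^2=-4\re x/|x-1|^2\ge1/(2h)$. Both $r$ and $\exp$ map the left half-plane into the
unit disk, and both have modulus at most $1/2$ at $-1$. By the Schwarz--Pick lemma, their
moduli at $x$ are at most
\[
\frac{\rho+1/2}{1+\rho/2}\le1-\frac{1-\rho^2}{6}\le1-\frac1{12h}.
\]
Hence $|r(x)^N-e^{Nx}|\le2e^{-N^2/(12t)}\le\eps_0/2$. Von Neumann's inequality for $W$ now
gives $\|r(hL)^N-e^{tL}\|\le\eps_0/2$.

The matrix $r(hL)^N$ is a product of at most $Ns$ contractions, one for each real pole or
conjugate pair in each step. A real pole costs one solve, and a pair has the form
\eqref{eq:pair} with $\hL=hL$. All poles satisfy $|\lambda|>1$ by the bound on $\Pi$, and
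$\re\lambda\ge|\lambda|/s$ by the sector theorem of Saff and Varga \cite{saffvarga}.
Truncating \eqref{eq:pair} after $K=\lceil s\log(8Ns/\eps_0)\rceil$ terms thus causes an
error of at most $2(1-1/s)^K\le\eps_0/(4Ns)$ per factor, and at most $\eps_0/2$ in the
product. Each application of $Y$ takes two solves, for a total of $O(NsK)$.
\end{proof}

\begin{remark}[PageRank as a black box]
For $L$ as in \eqref{eq:WL}, the matrix $\gamma(\gamma I-hL)^{-1}$ is a PageRank operator
up to a diagonal similarity. An error $\xi\le1/K$ in each of its applications changes a
truncated factor by $O(K\xi)$. Thus Fact~\ref{fact:pr} alone gives $\Ot(m\sqrt t)$
operations for $f_{\rm exp}$.
\end{remark}

\subsection{Counting the difficult shifts}\label{sec:count}

The shifts in Theorem~\ref{th:real} are fixed in advance and serve every contraction $W$.
To remove the dependence on $t$, we adapt them to the chain. Let $\sigma(z)$ be the
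smallest singular value of $zI-L$, a $1$-Lipschitz function of $z$. With $R=(zI-L)^{-1}$,
\begin{equation}\label{eq:neighbor}
(wI-L)^{-1}=\sum_{k\ge0}(z-w)^kR^{k+1}\qquad\text{for }|w-z|\le\sigma(z)/2 .
\end{equation}
This is Richardson iteration for the shift $w$, preconditioned by the shift $z$, and it
converges at rate $1/2$. The number of preconditioners needed along a curve is therefore
about $\int|dz|/\sigma(z)$. For a general dissipative matrix this integral can be infinite
on a segment of the imaginary axis. For a Markov generator it is of order $\sqrt n$ per
octave, up to a logarithm, \emph{whatever the transition rates}.

\begin{theorem}[Integrated resolvent bound]\label{th:res}
Let $L$ come from an Eulerian chain as in \eqref{eq:WL}, and let
$\tau=n\lceil\log_2n\rceil$. For every $y_0>0$,
\[
\int_{y_0}^{2y_0}\|(\ii yI-L)^{-1}\|\,dy\le88\sqrt\tau .
\]
\end{theorem}
\begin{proof}
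See Appendix~\ref{app:res}.
\end{proof}

We apply this on the circle
\[
\Gamma:=\{z:|z+2|=2+1/t\},
\]
which encloses the spectrum of $L$. On $\Gamma$ we have $|f_{\rm exp}|\le e$,
$|f_{\rm lazy}|\le e$ and $1/t\le\sigma(z)\le5$.

\begin{corollary}\label{cor:contour}
$\displaystyle\oint_\Gamma\frac{|dz|}{\sigma(z)}=O\big(\min\{\sqrt t,\sqrt\tau\log2t\}\big)$.
\end{corollary}
\begin{proof}
On $\Gamma$ we have $4\re z=4/t+1/t^2-|z|^2$ and $|z+1|\le4$. Therefore
\begin{equation}\label{eq:sig}
\sigma(z)\ge|z+1|-1\ge\frac{|z+1|^2-1}{5}\ge\frac{|z|^2+4/t}{10}\ge\frac{|\re z|}{4}.
\end{equation}
The part of $\Gamma$ with $|z|\ge1$ contributes $O(1)$. On the remaining arc, $y=\im z$ is
a parameter with $|y|<1$ and $|dz|\le2\,dy$. Integrating $10/(y^2+4/t)$ gives the bound
$O(\sqrt t)$.

For the other bound, \eqref{eq:sig} gives
$\sigma(\ii y)\le\sigma(z)+|\re z|\le5\sigma(z)$. Also $\sigma(-\ii y)=\sigma(\ii y)$,
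because $L$ is real. The range $|y|\le1/t$ contributes $O(1)$, and Theorem~\ref{th:res}
covers the rest in $O(\log2t)$ octaves.
\end{proof}

\subsection{A solver for complex shifts}\label{sec:solver}

For $z\in\Gamma$, put $\zeta=1/(1+z)$. Then
\[
(zI-L)^{-1}=\zeta(I-\zeta W)^{-1},\qquad|\zeta|\le t/(t+1).
\]
These systems are complex, so Fact~\ref{fact:pr} does not apply. We precondition them by
repeated squaring.

Let $J\ge2$ be the least integer with $(t/(t+1))^{2^J}\le\delta/2$, where
$\delta:=1/(100J^3)$. Then $J=O(\log2t)$. Let $W_0=W$ and $W_J=0$. For $0<j<J$, let $W_j$ be
the sparsifier of $W^{2^j}$ from Fact~\ref{fact:sv}, with this $\delta$. These matrices do
not depend on $\zeta$. With $B_j=\zeta^{2^j}W_j$, define
\begin{equation}\label{eq:ps}
G_J=I,\qquad G_j=\tfrac12\big[I+(I+B_j)G_{j+1}(I+B_j)\big]\quad(0\le j<J).
\end{equation}

\begin{theorem}[Squaring preconditioner]\label{th:solver}
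For all $|\zeta|\le t/(t+1)$ and $k\ge0$,
\[
\big\|\big(I-G_0(I-\zeta W)\big)^k\big\|\le2^{-k}\sqrt{2(t+1)} .
\]
\end{theorem}
\begin{proof}
See Appendix~\ref{app:solver}.
\end{proof}

Applying $G_0$ takes two products with each $B_j$, and $\|(I-\zeta W)^{-1}\|\le t+1$.
Hence $O(\log(2t/\xi))$ Richardson steps from a zero initial guess define a linear operator
$\widetilde R$ with $\|\widetilde R-(zI-L)^{-1}\|\le\xi$. For $\xi=(nt/\eps)^{-O(1)}$, both
$\widetilde R$ and its adjoint can be applied in $\Ot(m)$ operations.

\subsection{Algorithm}\label{sec:alg}

Algorithm~\ref{alg} evaluates Cauchy's formula
\[
f(L)v=\frac1{2\pi\ii}\oint_\Gamma f(w)(wI-L)^{-1}v\,dw
\]
one arc at a time, using a single shift to precondition each arc.

\begin{algorithm}[ht]
\caption{Approximate $f(L)v$ for $f=f_{\rm exp}$ or $f=f_{\rm lazy}$.}\label{alg}
\begin{algorithmic}[1]
\State Compute $W_1,\dots,W_{J-1}$
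\State $\xi\gets\eps_0/100$, \ $\kappa\gets\lceil\log_2(40t/\eps_0)\rceil$, \
$z\gets1/t$, \ $u\gets0$
\While{$\Gamma$ has not been traversed}
\State Let $\widetilde R$ approximate $(zI-L)^{-1}$ within $\xi$
\Comment{Section~\ref{sec:solver}}
\State Find $\nu$ with $\frac23\|\widetilde R\|\le\nu\le\|\widetilde R\|$\label{l:norm}
\State Let $z'$ be the point at arc length $1/(4\nu)$ after $z$, or the end of $\Gamma$ if
that comes first
\State $c_k\gets\frac1{2\pi\ii}\int_z^{z'}f(w)(z-w)^k\,dw$ \ for $0\le k<\kappa$\label{l:coef}
\State $u\gets u+\sum_{k<\kappa}c_k\widetilde R^{k+1}v$, \ $z\gets z'$
\EndWhile
\State\Return $\re u$
\end{algorithmic}
\end{algorithm}

\begin{itemize}
\item Line~\ref{l:norm}: take
$\nu=(\|(\widetilde R^*\widetilde R)^kg\|/\|g\|)^{1/(2k)}$ for a fresh Gaussian vector $g$.
With high probability, $g/\|g\|$ has an inverse polynomial component along a top singular
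vector. So $k=O(\log(nt/\eps))$ suffices for all arcs.
\item Line~\ref{l:coef}: repeated integration by parts gives $c_k$ in closed form. The
oscillation of $f$ along an arc therefore costs nothing.
\end{itemize}

\begin{theorem}[Upper bound]\label{th:main}
Let $P$ be any column stochastic matrix and $p$ any distribution. For $f=f_{\rm exp}$ or
$f=f_{\rm lazy}$, the vector $f(P-I)p$ can be computed with $\ell^1$-error at most $\eps$,
with high probability, in $\Ot(m\sqrt{\min\{n,t\}})$ operations.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:euler} and run Algorithm~\ref{alg}. Consider the arc that starts at
$z$, and put $R=(zI-L)^{-1}$. Since $\|R\|\ge1/5$ and $\xi\le1/20$, the nominal length
$1/(4\nu)$ lies between $\sigma(z)/5$ and $\sigma(z)/2$. For $w$ on the arc, both
$|w-z|\,\|R\|$ and $|w-z|\,\|\widetilde R\|$ are at most $1/2$. By \eqref{eq:neighbor},
\[
\Big\|(wI-L)^{-1}-\sum_{k<\kappa}(z-w)^k\widetilde R^{k+1}\Big\|
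\le2^{1-\kappa}t+\xi\sum_{k\ge0}(k+1)2^{-k}\le0.09\,\eps_0 .
\]
The radius of $\Gamma$ is at most $3$ and $|f|\le e$ on $\Gamma$. So the total error is at
most $0.27e\,\eps_0<\eps_0$, as required by \eqref{eq:eps0}.

On each arc $\sigma(w)\le\frac32\sigma(z)$. Every arc but the last therefore contributes at
least $2/15$ to $\oint_\Gamma|dw|/\sigma(w)$. By Corollary~\ref{cor:contour} there are
$\Ot(\sqrt{\min\{n,t\}})$ arcs. Each takes $\Ot(1)$ applications of $\widetilde R$ and
$\widetilde R^*$, at $\Ot(m)$ operations apiece.
\end{proof}

\section{Optimality}\label{sec:lower}

The \emph{$k$-cycle hypothesis} \cite{ancona} states that for every $c>0$ there is a $k$
such that no algorithm detects a directed cycle of length $k$ in a graph with $M$ edges in
time $O(M^{2-c})$. It covers algorithms that use fast matrix multiplication. The reduction
below is unconditional. It uses only small integers, so it is valid on a word RAM as well
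as in the model of Remark~\ref{rem:model}.

\begin{theorem}[Lower bound]\label{th:lower}
Let $0<c\le1/2$. Suppose that one given entry of $f(P-I)p$, with $p$ a point mass, can be
estimated within $\eps$ in time
\begin{enumerate}
\item[(i)] $\Ot(m\min\{n,t\}^{1/2-c})$ for $f=f_{\rm exp}$ or for $f=f_{\rm lazy}$, or
\item[(ii)] $\Ot(m\min\{n,t\}^{1-c})$ for $f=f_{\rm walk}$.
\end{enumerate}
Then, for every fixed $k$, directed $k$-cycles can be detected in time $\Ot(M^{2-c})$, and
the $k$-cycle hypothesis is false.
\end{theorem}
\begin{proof}
Color the vertices at random by $\mathbb Z_k$ and keep only the edges from color $j$ to
color $j+1$, as in \cite{ayz}. A given $k$-cycle survives with probability at least
$k^{-k}$, and every closed walk of length $k$ is now a cycle. So it suffices to detect
closed walks of length $k$. After isolated vertices are removed, the vertex set $V$ has at
most $2M$ elements.

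Fix vertices $b_1,\dots,b_a$ and an integer $g\ge1$. Build a chain with two lines of states
$u_0,\dots,u_{ag}$ and $v_0,\dots,v_{ag}$, layers $V\times\{0,\dots,k\}$, and an absorbing
sink. The moves are as follows.
\begin{itemize}
\item The chain advances one state at a time along either line, except that $u_{ig}$ moves
to $(b_i,0)$ with probability $1/a$, for $1\le i\le a$.
\item For $j<k$, the state $(x,j)$ moves to $(x',j+1)$, where $x'$ is a uniformly chosen
out-neighbor of $x$.
\item The state $(b_i,k)$ moves to $v_{ig}$. Every move left undefined leads to the sink.
\end{itemize}
There are $O(M+ag)$ transitions.

Let $\pi_\ell$ be the probability of being at $v_{ag}$ after $\ell$ steps from $u_0$, and
let $\ell_0=ag+k+2$. A route that enters the layers at $b_i$ and leaves them at $b_{i'}$
has length $\ell_0+(i-i')g$. Thus $\pi_\ell=0$ whenever $0<|\ell-\ell_0|<g$. Moreover
$\pi_{\ell_0}\ge1/(eaM^k)$ if some $b_i$ lies on a closed walk of length $k$, and
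$\pi_{\ell_0}=0$ otherwise.

In case (ii), take $g=1$, $t=\ell_0$ and $\{b_i\}=V$. This is a single instance with
$m,t=O(M)$ and $\eps=M^{-O(k)}$, which is solved in time $\Ot(M^{2-c})$.

In case (i), take $g=6(k+4)a\lceil\log M\rceil$, so that $\ell_0\le2ag$. Take $t=\ell_0$
for $f_{\rm exp}$ and $t=2\ell_0$ for $f_{\rm lazy}$. The entry at $v_{ag}$ equals
$\mathbb E\,\pi_X$, where $X$ is Poisson or binomial with mean $\ell_0$. Stirling's formula
and the Chernoff bound give
\[
\Pr[X=\ell_0]\ge\frac1{3\sqrt{\ell_0}},\qquad
\Pr[|X-\ell_0|\ge g]\le2e^{-g^2/(3\ell_0)}\le2M^{-k-4}.
\]
For large $M$, the entry is at least $M^{-k-3}$ if the closed walk exists, and at most
$2M^{-k-4}$ if it does not. Accuracy $\eps=M^{-k-3}/3$ separates these cases. Split $V$
into $O(\sqrt M)$ groups of size $a\le\sqrt M$. Each group gives an instance with
$m,t=\Ot(M)$, which is solved in time $\Ot(M^{3/2-c})$. The total is $\Ot(M^{2-c})$.
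\end{proof}

\begin{remark}[Nearly linear time]
By Lemma~\ref{lem:euler}, Theorem~\ref{th:lower} remains true for strongly connected
Eulerian graphs with polynomially bounded integer weights. It therefore applies to the
question in \cite{appsv}. Taking $k=3$ and $\{b_i\}=V$ also shows that a nearly linear
algorithm for any of the three functions would detect triangles in time $\Ot(|V|^2)$.
\end{remark}

\section{Conclusions}

The transient distribution of any continuous-time chain or lazy walk can be computed in
$\Ot(m\sqrt{\min\{n,t\}})$ operations. For sparse chains with $t\ge n$, this lowers the
cost from quadratic to $\Ot(n^{3/2})$. Under the $k$-cycle hypothesis no smaller exponent
is possible, and ordinary $t$-step walks remain quadratic. Real shifts with the
preconditioner of \cite{skpd} give a second route to the factor $\sqrt t$ in continuous time, and the scarcity of nearly
undamped oscillations accounts for the factor $\sqrt n$.

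The results are asymptotic. The polylogarithmic factors are large, and no implementation or
rounding-error analysis is given here. For dense chains and long horizons, repeated
squaring is still faster once $m$ exceeds $n^{\omega-1/2}$, and the best bound at
intermediate densities remains open.

\appendix
\section{Proofs}\label{app}

\subsection{Proof of Theorem~\ref{th:res}}\label{app:res}

Write $L=-U+\ii H$ with $U$ and $H$ Hermitian, so that $U\succeq0$. Let $\|\cdot\|_*$ be
the trace norm and $\|\cdot\|_F$ the Frobenius norm. The proof has two steps. The first
lemma counts the directions in which oscillation dominates damping, and the second converts
this into a count of shifts.

\begin{lemma}[Few oscillating directions]\label{lem:index}
For every $k>0$, the matrix $H-kU$ has at most $\tau/k$ positive eigenvalues.
\end{lemma}
\begin{proof}
By congruence we may replace $U$ and $H$ by
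\[
U_0=D-\tfrac12(\Phi+\Phi^T),\qquad H_0=\tfrac1{2\ii}(\Phi-\Phi^T).
\]
The matrix $U_0$ is the Laplacian of a connected undirected graph, and $H_0\mathbf 1=0$.
Let $S$ be the square root of the pseudoinverse of $U_0$, and put $T=SH_0S$. The number in
question is the number of eigenvalues of $T$ that exceed $k$. So it suffices to prove
$\|T\|_*\le\tau$.

Put $x_a=Se_a$. Then $\varrho(a,b)=\|x_a-x_b\|^2$ is the effective resistance, which
satisfies the triangle inequality \cite{klein}. Since $\Phi$ is a circulation, it is a sum
of simple directed cycles $C$ with weights $w_C>0$. Let $\varrho(C)$ be the sum of
$\varrho(a,b)$ over the edges of $C$. From
$U_0=\frac12\sum_Cw_C\sum_{(a,b)\in C}(e_a-e_b)(e_a-e_b)^T$ we obtain
\begin{equation}\label{eq:foster}
\tfrac12\sum_Cw_C\,\varrho(C)=\tr(SU_0S)=n-1 .
\end{equation}
With $x\wedge y=xy^T-yx^T$, we also have
\[
T=\frac1{2\ii}\sum_Cw_C\,T_C,\qquad T_C=\sum_{(a,b)\in C}x_b\wedge x_a .
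\]

Replace two consecutive edges $(a,b)$ and $(b,c)$ of a cycle by $(a,c)$. This subtracts
$(x_c-x_b)\wedge(x_b-x_a)$ from $T_C$, and the trace norm of that matrix is at most
\[
2\|x_c-x_b\|\,\|x_b-x_a\|\le\varrho(a,b)+\varrho(b,c).
\]
In one round, do this to disjoint pairs of edges, leaving at most one edge unpaired. The
round changes $T_C$ by at most $\varrho(C)$ in trace norm. By the triangle inequality it
does not increase $\varrho(C)$. After $\lceil\log_2n\rceil$ rounds only a loop remains, and
its $T_C$ is zero. Hence $\|T_C\|_*\le\lceil\log_2n\rceil\varrho(C)$, and
\eqref{eq:foster} gives $\|T\|_*\le\tau$.
\end{proof}

\begin{lemma}[Few separated shifts]\label{lem:sep}
Let $0<\delta\le y_0/8$. Suppose that $y_1<\dots<y_K$ lie in $[y_0,2y_0]$, are at least
$60\delta$ apart, and satisfy $\sigma(\ii y_j)\le\delta$. Then $K\le16\tau\delta/y_0$.
\end{lemma}
\begin{proof}
Choose unit vectors $x_j$ with $Lx_j=\ii y_jx_j+r_j$ and $\|r_j\|\le\delta$. Let $X$ and
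$E$ have columns $x_j$ and $r_j$, and put $G=X^*X$ and $Y=\operatorname{diag}(y_j)$. The
Hermitian and skew-Hermitian parts of $X^*LX=\ii GY+X^*E$ give
\begin{align}
-X^*UX&=\tfrac{\ii}2(GY-YG)+\tfrac12(X^*E+E^*X),\label{eq:herm}\\
X^*HX&=\tfrac12(GY+YG)+\tfrac1{2\ii}(X^*E-E^*X).\label{eq:skew}
\end{align}
The diagonal of \eqref{eq:herm} shows that $x_j^*Ux_j\le\delta$. As $U\succeq0$, it follows
that $|x_j^*Ux_l|\le\delta$ and $\|X^*UX\|_*\le K\delta$. The off-diagonal entries of
\eqref{eq:herm} then give
\[
|G_{jl}|\le\frac{4\delta}{|y_j-y_l|}\le\frac1{15|j-l|},\qquad
\|G-I\|_*\le\sqrt K\,\|G-I\|_F\le\frac{\pi K}{15\sqrt3}\le\frac K8 .
\]
Also $\|X^*E\|_*\le\|X\|_F\|E\|_F\le K\delta$.

Take $k=y_0/(8\delta)$. By \eqref{eq:skew}, $X^*(H-kU)X=Y+Z$, where $Z$ is Hermitian and
\[
\|Z\|_*\le2y_0\cdot K/8+K\delta+kK\delta\le Ky_0/2 .
\]
So at most $K/2$ eigenvalues of $Z$ are $\le-y_0$. Since $Y\succeq y_0I$, the matrix $Y+Z$
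is positive definite on a subspace of dimension at least $K/2$. Hence $H-kU$ has at least
$K/2$ positive eigenvalues, and Lemma~\ref{lem:index} gives $K/2\le\tau/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:res}]
Let $\mu(\delta)$ be the measure of $\{y\in[y_0,2y_0]:\sigma(\ii y)\le\delta\}$. For
$\delta\le y_0/8$, take a maximal family as in Lemma~\ref{lem:sep}. The intervals of length
$120\delta$ centered at its points cover this set, so
$\mu(\delta)\le1920\tau\delta^2/y_0$. For larger $\delta$ the same inequality follows from
$\mu(\delta)\le y_0$. Therefore
\[
\int_{y_0}^{2y_0}\frac{dy}{\sigma(\ii y)}
=\int_0^\infty\frac{\mu(\delta)}{\delta^2}\,d\delta
\le\int_0^\infty\min\Big\{\frac{1920\tau}{y_0},\frac{y_0}{\delta^2}\Big\}\,d\delta
=2\sqrt{1920\tau}<88\sqrt\tau .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:solver}}\label{app:solver}

Here $\delta=1/(100J^3)$, as in Section~\ref{sec:solver}. For $0\le j\le J$, define
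\[
C_j=(\zeta W)^{2^j},\qquad A_j=I-B_j,\qquad
\Delta_j=I-C_j^*C_j,\qquad\Delta_j'=I-C_jC_j^* .
\]
The last two matrices are positive definite. Writing $\|x\|_\Delta^2=x^*\Delta x$, we have
\begin{equation}\label{eq:sv}
|x^*(B_j-C_j)y|\le\delta\,\|x\|_{\Delta_j'}\|y\|_{\Delta_j}.
\end{equation}
For $j=0$ the left side vanishes. For $0<j<J$ this follows from Fact~\ref{fact:sv} and
$|\zeta|\le1$. For $j=J$ it follows from $B_J=0$ and $\|C_J\|\le\delta/2$.

Put $N_j=\sum_{i=j}^J2^{j-i}\Delta_i$ and $N_j'=\sum_{i=j}^J2^{j-i}\Delta_i'$. We measure
errors and inverses, respectively, in the norms
\[
[M]_j=\|(N_j')^{-1/2}MN_j^{-1/2}\|,\qquad\{M\}_j=\|N_j^{1/2}M(N_j')^{1/2}\| .
\]
Directly from the definitions,
\begin{equation}\label{eq:rules}
\begin{gathered}
[M_1M_2M_3]_j\le[M_1]_j\{M_2\}_j[M_3]_j,\qquad
\{M_1M_2M_3\}_j\le\{M_1\}_j[M_2]_j\{M_3\}_j,\\
[M]_j\le2[M]_{j+1},\qquad[B_j-C_j]_j\le\delta .
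\end{gathered}
\end{equation}
The third inequality uses $N_j\succeq\frac12N_{j+1}$, and the fourth uses
$N_j\succeq\Delta_j$, together with their primed versions. Three lemmas now bound the
inverses, the error made at one level, and the accumulated error.

\begin{lemma}[Inverses]\label{lem:inv}
Each $A_j$ is invertible, and $\{A_j^{-1}\}_j\le6J^2$.
\end{lemma}
\begin{proof}
Write $C,\Delta,\Delta'$ for $C_j,\Delta_j,\Delta_j'$, and let $q=J-j$. The energy lost in
$2^a$ steps is a sum of nonnegative terms,
\[
I-(C^{2^a})^*C^{2^a}=\sum_{l<2^a}(C^l)^*\Delta C^l ,
\]
and the same holds for the adjoint. Consequently
\begin{equation}\label{eq:weights}
N_j=\sum_lw_l(C^l)^*\Delta C^l,\qquad N_j'=\sum_lw_lC^l\Delta'(C^l)^*,
\end{equation}
with $w_l\ge0$ and $\sum_lw_l=q+1$. The same identity gives
$\sum_{l\ge0}\|\Delta^{1/2}C^ly\|^2\le\|y\|^2$. With $S_a=\sum_{l<2^a}C^l$, the
Cauchy--Schwarz inequality then yields, for all $l\ge0$,
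\[
\|\Delta^{1/2}C^lS_a\|\le2^{a/2},\qquad\|S_aC^l(\Delta')^{1/2}\|\le2^{a/2}.
\]

Iterating $(I-C)^{-1}=\frac12[I+(I+C)(I-C^2)^{-1}(I+C)]$ gives
\[
(I-C)^{-1}=\sum_{a<q}2^{-a-1}S_a^2+2^{-q}S_q(I-C_J)^{-1}S_q .
\]
Since $\|(I-C_J)^{-1}\|\le2$, we obtain
$\|\Delta^{1/2}C^l(I-C)^{-1}C^{l'}(\Delta')^{1/2}\|\le q/2+2$ for all $l,l'\ge0$. By
\eqref{eq:weights}, $\{(I-C)^{-1}\}_j$ is the norm of the block matrix formed from these
blocks, scaled by $\sqrt{w_lw_{l'}}$. It is therefore at most $(q+1)(q/2+2)\le3J^2$.

Finally, $A_j=(I-C)-(B_j-C)$ and $3J^2\delta\le1/2$. The claim follows from
\eqref{eq:rules} and a Neumann series.
\end{proof}

\begin{lemma}[One level]\label{lem:one}
For $j<J$, the matrix $\Theta_j=B_{j+1}-B_j^2$ satisfies $[\Theta_j]_{j+1}\le4\delta$.
\end{lemma}
\begin{proof}
With $M=B_j-C_j$,
\[
\Theta_j=(B_{j+1}-C_{j+1})-MC_j-C_jM-M^2 .
\]
We have $\Delta_{j+1}=\Delta_j+C_j^*\Delta_jC_j$ and
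$\Delta_{j+1}'=\Delta_j'+C_j\Delta_j'C_j^*$. By \eqref{eq:sv}, each of the first three
terms has bilinear form at most $\delta\|x\|_{\Delta_{j+1}'}\|y\|_{\Delta_{j+1}}$. For the
last term, write $M=\delta(\Delta_j')^{1/2}M_0\Delta_j^{1/2}$ with $\|M_0\|\le1$. Since
$\Delta_j,\Delta_j'\preceq I$, its form obeys the same bound with $\delta^2$ in place of
$\delta$.
\end{proof}

\begin{lemma}[All levels]\label{lem:all}
The errors $E_j=A_j-A_jG_jA_j$ satisfy $[E_0]_0\le7J\delta$.
\end{lemma}
\begin{proof}
Clearly $E_J=0$. For $j<J$, write $A=A_{j+1}$, $\Theta=\Theta_j$ and
$S=I-B_j^2=A+\Theta$. Since $A_j(I+B_j)=(I+B_j)A_j=S$ and $A_j^2+S=2A_j$, the recursion
\eqref{eq:ps} gives $2E_j=S-SG_{j+1}S$. Substituting
$G_{j+1}=A^{-1}-A^{-1}E_{j+1}A^{-1}$ yields
\[
2E_j=-\Theta-\Theta A^{-1}\Theta+(I+\Theta A^{-1})E_{j+1}(I+A^{-1}\Theta).
\]
Let $u=24J^2\delta=0.24/J$. By \eqref{eq:rules} and Lemmas~\ref{lem:inv}
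and~\ref{lem:one},
\[
[E_j]_j\le[2E_j]_{j+1}\le4\delta(1+u)+(1+u)^2[E_{j+1}]_{j+1}.
\]
Hence $[E_0]_0\le4J\delta(1+u)^{2J}\le4e^{0.48}J\delta\le7J\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:solver}]
We have $A_0=I-\zeta W$ and $I-G_0A_0=A_0^{-1}E_0$. By Lemmas~\ref{lem:inv}
and~\ref{lem:all},
\[
\|N_0^{1/2}(I-G_0A_0)N_0^{-1/2}\|\le\{A_0^{-1}\}_0[E_0]_0\le42J^3\delta<1/2 .
\]
The claim follows because $(t+1)^{-1}I\preceq\Delta_0\preceq N_0\preceq2I$.
\end{proof}

\end{document}
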